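\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Au}{A_{\mathrm{u}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vt}{\mathord{\parallel}}
\newcommand{\hz}{\mathord{\asymp}}
\newcommand{\one}{\mathbf{1}}
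\newcommand{\zip}{\mathrm{zip}}
\newcommand{\unzip}{\mathrm{unzip}}
\newcommand{\sinv}[2]{s^{#1}_{\mathfrak{sl}_{#2}}}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}
\title{On the independence of $s$-invariants from $\mathfrak{sl}_N$-link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $N\geq 2$ and every characteristic $p$ there is a concordance homomorphism $\sinv{p}{N}$ coming from $\mathfrak{sl}_N$-link homology. We determine exactly which values these take simultaneously, for all $p$ and all $N$ up to any given bound. In particular, they are linearly independent. For $N=3$ this completes results of Sch\"utz, and for $N=2$ it answers a question of Lipshitz--Sarkar. We also prove Lewark's conjecture that $\tau$ and the Lobb--Wu invariants are linearly independent.
\end{abstract}

\maketitle

\section{Introduction}

Rasmussen's concordance homomorphism \cite{Ras} can be varied in two ways. One can change the characteristic of the ground field, or one can follow Lobb \cite{Lob1,Lob2} and Wu \cite{Wu} and replace $\mathfrak{sl}_2$ by $\mathfrak{sl}_N$. Sch\"utz \cite{Sch} combined the two for $N=3$. He defined homomorphisms $\sinv{p}{3}$ on the smooth concordance group $\mathfrak{C}$ for all $p$. His main theorem says that $\sinv{3}{3}$ is a slice-torus invariant with image $2\Z$, and he showed by computer that $p=0,2,3$ give linearly independent homomorphisms.

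How different these invariants are has been known only in small cases. Lipshitz--Sarkar \cite[Question 6.1]{LS} asked whether the Rasmussen invariants of the various prime fields are linearly independent. Calculations confirm this for a few small primes, see \cite{LZ}, and the question is recorded as open in \cite{KS}. Lipshitz \cite{Lip} recently studied these invariants on a group of abstract complexes, where they are independent. In characteristic $0$, Lewark \cite{Lew} showed that $\tau,\sinv{0}{2},\sinv{0}{3},\sinv{0}{N}$ are independent for each $N\geq 4$, and conjectured that $\tau$ and all $\sinv{0}{N}$ together are independent.

In this paper we consider $\sinv{p}{N}$ for all $N\geq 2$, with $p$ a prime or $0$. It is the reduced invariant of Lewark--Lobb \cite{LL} for the polynomial $X^N-X$ if $p$ is a prime dividing $N$, and for $(X+1)^N-1$ otherwise. This recovers the invariants mentioned above.

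\begin{theorem}\label{thm:main}
Each $\sinv{p}{N}$ is a homomorphism on $\mathfrak{C}$ with $|\sinv{p}{N}|\leq 2g_4$, and it equals $2g_4$ on positive torus knots. Let $N_0\geq 2$, and let numbers $a_{N,p}$ be given for $2\leq N\leq N_0$ and all $p$. There is a knot $K$ with $\sinv{p}{N}(K)=a_{N,p}$ for all these $N$ and $p$ if and only if
\begin{enumerate}
\item $a_{N,p}\in 2\Z$ if $p$ is a prime dividing $N$, and $a_{N,p}\in\frac{2}{N-1}\Z$ otherwise;
\item $a_{N,p}=a_{N,0}$ for all but finitely many $p$.
\end{enumerate}
\end{theorem}

For $N=3$, the sequences $(\sinv{p}{3}(K))_p$ are therefore exactly the integer sequences that are even at $p=3$ and agree with their value at $p=0$ for large $p$. So the parity condition of \cite[Thm.1.1]{Sch} is the only restriction at any individual prime.

\begin{corollary}\label{cor:indep}\mbox{ }
\begin{enumerate}
\item The homomorphisms $\sinv{p}{N}$, for all $N\geq 2$ and all $p$, are linearly independent. In particular, so are the Rasmussen invariants of the prime fields.
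\item The homomorphisms $\tau,\sinv{0}{2},\sinv{0}{3},\sinv{0}{4},\ldots$ are linearly independent.
\end{enumerate}
\end{corollary}

The necessity of the conditions in Theorem \ref{thm:main} is easy, and the work lies in constructing knots. The dependence on $N$ is seen on twisted torus knots, for which Theorem \ref{thm:braid} gives a closed formula. The dependence on $p$ comes from the next result. It applies to the invariants $s_f$ of all \emph{potentials} $f$, that is, monic separable polynomials with $f(0)=0$.

\begin{theorem}\label{thm:isolate}
Let $K$ be a knot, $p$ a prime and $N_0\geq 2$. There is a knot $K'$ such that for every potential $f$ of degree at most $N_0$ over a field $\F$,
\[
s_f(K')=\begin{cases} s_f(K) & \chr\F=p,\\ 0 & \chr \F\neq p.\end{cases}
\]
\end{theorem}

To prove it, we express the complex of a link made of twisted bands as the hypercohomology of a sheaf on a product of projective lines, so that twisting a band tensors the sheaf with a line bundle. Up to a bounded error in the twisting, cycles can then be built from rational $1$-forms on the space of flows of the underlying graph. For the tetrahedron we find forms whose existence depends on binomial coefficients $\binom{n}{j}$ with $n$ close to a power of $p$. Taking a high power makes the effect larger than the error. We do not estimate the error, so we get no bound on the crossing number of $K'$.

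Several ideas are taken from earlier work. The complex of a twisted band is due to Krasner \cite{Kra}. That the amount of twisting at which $s$ jumps depends on the characteristic was studied by Lewark--Zibrowius \cite{LZ}. Viewing full twists as line bundles goes back to Gorsky--Negu\c{t}--Rasmussen \cite{GNR}. The varieties we use are those of Ardila--Boocher \cite{AB} and De Concini--Procesi \cite{DP}. Section \ref{sec:braid} was guided by the descriptions of stable torus knot homology in \cite{GOR,Hog}, and its Koszul complex is modelled on the $y$-ification of \cite{GH}.

\section{Generalities on $\mathfrak{sl}_N$-link homology}

Let $f$ be a potential of degree $N\geq 2$ over a field $\F$. Field extensions will not affect our invariants, so we assume that $f$ splits. Put $R=\F[h]$ with $|h|_q=|X|_q=2$, and homogenize:
\[
f=b_1X+b_2X^2+\cdots+b_NX^N,\qquad b_i\in\F\,h^{N-i},\quad b_1\neq 0,\quad b_N=1.
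\]
Let $A=R[X]/(f)$. We write $f[x_1,\ldots,x_k]$ for the divided differences of $f$. Thus $f[x,x']=(f(x)-f(x'))/(x-x')$, and $f[0,\ldots,0]=b_{k-1}$ if there are $k\geq2$ arguments.

We use the equivariant foams of Robert--Wagner \cite{RW} and the associated tangle complexes \cite{QR,ETW}. These are defined over $\Z$ for the general monic polynomial, and we specialize them to $f$. Grading conventions follow \cite{Sch}, and we write $T$ also for the complex $C(T)$ of a tangle. We need the following standard facts.

\begin{enumerate}
\item[(F1)] The complexes are invariant up to homotopy equivalence and compatible with planar gluing. Mirroring a tangle dualizes its complex. Dots on the same component induce homotopic maps.
\item[(F2)] Morphism spaces of webs are, up to shift, the state spaces of the glued closed webs. They are free over $A$, acting by a dot on any thin edge. On thin circles the theory is the TQFT with $q^{1-N}A$ for a circle. A saddle has degree $N-1$, and two opposite saddles compose to $\pm f[x,x']$.
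\item[(F3)] With the identity web $\one$ in homological degree $0$, and $W$ the web with a thick edge, the positive and the negative crossing are
\[
\sigma=[\,q^NW\xrightarrow{\unzip}q^{N-1}\one\,],\qquad \sigma^{-1}=[\,q^{1-N}\one\xrightarrow{\zip}q^{-N}W\,].
\]
Write $x_i$ for dots at the top and $x_i'$ for dots at the bottom. Then $\unzip\circ\zip=\pm(x_1-x_2)$. For $k>0$ we have $\sigma^k\simeq[W\to\cdots\to W\to\one]$ with $k$ copies of $W$. Read from the right, the maps are $\unzip$, and then alternately $x_1-x_1'$ and $\zip\circ\unzip$.
\item[(F4)] After inverting $h$, the complex splits according to the colorings of the arcs by roots of $f$. A summand is contractible unless the coloring is constant on components. In that case it is equivalent to a single colored web. Its homological degree is minus the sum of the signs of the crossings between differently colored strands.
\end{enumerate}
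Fact (F4) is proved in \cite{RoW} over $\C$. It only uses that differences of roots are invertible, compare \cite[\S5]{Sch}.

We call the summand in which all arcs have color $0$ the \emph{Lee summand}. The \emph{Lee coefficient} of a chain map, or of a cycle, is its component between, or in, the Lee summands. It lies in a free $R[h^{-1}]$-module of rank one.

\begin{definition}
For tangle complexes with the same boundary, possibly with $q$-shifts, we write $T\preceq T'$ if there is a chain map $T\to T'$ of bidegree $(0,0)$ with non-zero Lee coefficient.
\end{definition}

A map supported in a disc preserves the colors on and outside its boundary. Hence Lee coefficients multiply under gluing. They also multiply under a composition $T\to T'\to T''$ if $T'$ has no closed components, or if the second map is supported in discs containing no closed component of $T'$. All our compositions are of this kind. Mirroring reverses $\preceq$.

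For a knot $K$, let $\widetilde C(K)=q^{N-1}C(K)/xC(K)$, where $x$ is the dot at a basepoint. By (F4) its homology modulo torsion has rank one and lies in homological degree $0$. We write it as $q^{(N-1)s_f(K)}R$, and this defines $s_f(K)$. If two knots differ only in tangles $T\preceq T'$, then the knot containing $T'$ has the smaller or equal invariant. We put $\sinv{p}{N}=s_f$ for the two potentials named in the introduction.

\begin{proposition}\label{prp:basic}
The invariant $s_f$ is a homomorphism $\mathfrak{C}\to\frac{2}{N-1}\Z$ with $|s_f|\leq 2g_4$, and it equals $2g_4$ on positive torus knots. For $f=X^N-X$ its values lie in $2\Z$. For every knot $K$ we have $\sinv{p}{N}(K)=\sinv{0}{N}(K)$ for almost all $p$.
\end{proposition}

\begin{proof}
The first statement is proved over $\C$ in \cite{LL}, and the argument works over any field. A connected cobordism of genus $g$ induces a map of reduced complexes of degree $2g(N-1)$ with non-zero Lee coefficient. We have $\widetilde C(K\#K')\cong\widetilde C(K)\otimes_R\widetilde C(K')$. For a positive diagram with writhe $w$ and $r$ Seifert circles, $H^0$ is generated by undotted discs, so $s_f=w-r+1$.

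For any knot diagram, the product of $f[x_v,0]$ over the Seifert circles $v$ without the basepoint is a non-torsion cycle. Its degree $(N-1)(w+r-1)$ is divisible by $2(N-1)$. This gives $s_f\in\frac2{N-1}\Z$. For $f=X^N-X$ the complex is defined over $\F[h^{N-1}]$, so $s_f\in 2\Z$.

Finally, the complexes for $p\nmid N$ are base changes of one complex over $\Z[1/N][h]$. The existence of a cycle with non-zero Lee coefficient in a given degree is a condition on the ranks of matrices over $\Z[1/N]$. Apply this to the least such degree in characteristic $0$ and to the degree below it.
\end{proof}

\begin{remark}
For $N=2$ we get Rasmussen's invariants, by \cite{BHPW}. For $p=0$ we get the invariants of Lobb and Wu, by \cite{LL}. For $N=3$, the properties of foams that we use also hold in the Mackaay--Vaz category \cite{MV}, and everything below may be read there. Let $s$ be the invariant defined in \cite[\S6]{Sch}. It is shown there that some class in $q$-degree $2s(K)-2$ has non-zero components for all three roots. Its image in $\widetilde C(K)$ gives $\sinv{p}{3}\leq s$. Both sides are homomorphisms, so they agree.
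\end{remark}

\section{Twisted bands and line bundles}\label{sec:bands}

Let $\vt$ be the tangle of two oppositely oriented vertical strands, and $\hz$ the other crossingless tangle. Let $x,x'$ be the dots on the upper and lower arc of $\hz$. Denote by $[m]$ the result of adding $m$ full twists to $\vt$, with negative crossings for $m>0$. Put $[\infty]=q^{1-N}\hz$.

Let $u$ and $\xi$ be an even and an odd variable of bidegrees $(2,-2N)$ and $(1,-2)$. Consider the $2$-periodic complex
\[
\cT=[\infty]\otimes\Z[u^{\pm1}]\otimes\textstyle\bigwedge[\xi],\qquad d=(x-x')\,\xi+u\,f[x,x']\,\partial_\xi .
\]
Let $\cT_+$ be its part in degrees $\geq 0$. Let $\cT_m$ consist of its terms in degrees $<2m$, followed by a saddle to $q^{-2Nm}\vt$ in degree $2m$. The opposite saddle, with a suitable sign, extends the inclusion of the lower terms to a chain map $\cT_m\to\cT$.

\begin{lemma}\label{lm:twist}
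For all $m\in\Z$ we have $[m]\simeq\Cone(\cT_+\oplus\cT_m\to\cT)[-1]$. For $m\geq 0$ this is equivalent to the complex
\begin{equation}\label{eq:twist}
\hz\xrightarrow{x-x'}\hz\xrightarrow{f[x,x']}\hz\xrightarrow{x-x'}\cdots\xrightarrow{x-x'}\hz\xrightarrow{\text{saddle}}\vt
\end{equation}
in degrees $0,\ldots,2m$, and $[-m]$ is its dual.
\end{lemma}

\begin{proof}
Cancelling equal terms reduces the cone to (\ref{eq:twist}) or its dual. It remains to prove (\ref{eq:twist}), which is Krasner's calculation \cite{Kra}. Here is an argument valid over any field.

Apply the octahedral axiom to $\unzip\circ\zip$. It shows that $\sigma^{-1}$ is an iterated cone of $q^{1-N}\one$ in degree $0$, of $q^{-1-N}\one$ in degree $1$, and of $q^{-2N}\sigma$ shifted up by two degrees. Use this at one crossing of $[m+1]$. By induction, $[m]$ is equivalent to a complex with the objects and shifts of (\ref{eq:twist}). Since $[m]$ is invertible, it is indecomposable, so no differential vanishes. By degrees, the last one is a scalar multiple of the saddle. In $\End(\hz)=A\otimes A$, the annihilators of the saddle and of $f[x,x']$ are generated by $x-x'$, and that of $x-x'$ is generated by $f[x,x']$. So degrees determine all other differentials up to non-zero scalars.
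\end{proof}

Projecting to $\cT_+$ and then to its degree $0$ term gives the \emph{cut map} $[m]\to[\infty]$. The Lee summands of $\cT$, of $\cT_m$ and of the positive part of $\cT_+$ are contractible. So the cut map and its dual show
\begin{equation}\label{eq:cut}
q^{2(N-1)}[\infty]\preceq[m]\preceq[\infty].
\end{equation}

A \emph{band diagram} consists of disjoint discs in the plane, with counterclockwise boundary circles, and of disjoint chords. Each chord either joins two circles outside the discs, or lies inside one disc. The circles $V$ and the chords $E$ form a graph. We assume that it is connected, with first Betti number $g$, and we orient each edge $e$ from $e^-$ to $e^+$. For $m\in\Z^E$, let $L_m$ be the link obtained by putting $[m_e]$ at each chord $e$, in such a way that putting $\hz$ would restore the circles.

Fix a circle $v_0$ with dot $x_0$. Then $C(L_m)$ is a complex of free $A$-modules. Let $\Au$ be the ring generated over $\Z$ by the coefficients of the general monic polynomial of degree $N$ and a root $x_0$. It is a polynomial ring in $N$ variables, and $A$ is an $\Au$-algebra. Put $H=f'(x_0)$.

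Let $\PP=(\PP^1)^E$ over $\Au$, with coordinates $u_e$, and let $\Aff\subset\PP$ be the part where all $u_e$ are finite. We regard $\cO(m)$ as the sheaf of functions with poles of order at most $m_e$ along $u_e=\infty$. An integer $c$ also stands for $(c,\ldots,c)\in\Z^E$.

The complex $\cT_+$ is finitely generated over $\Z[u]$. The complex $\cT_m$ is finitely generated over $\Z[u^{-1}]$, where $u^{-1}$ acts on $\vt$ by the saddle. Both localize to $\cT$, and $\cT_m=u^m\cT_0$. Inserting $\cT_+$ or $\cT_0$ at each chord and applying the TQFT therefore defines, chart by chart, a coherent sheaf $\cG$ on $\PP$ with an $\cO$-linear differential. It is flat over $\Au$. Inserting the cones of Lemma \ref{lm:twist} gives the \v{C}ech complex of $\cG(m)$ for the product cover. Hence
\begin{equation}\label{eq:cech}
C(L_m)\simeq R\Gamma(\PP,\cG(m)\otimes_{\Au}A).
\end{equation}
All sheaves here are equivariant for the torus recording the bigrading. The homological degree in (\ref{eq:cech}) is the sum of the \v{C}ech degree and the internal one.

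For $v\in V$ let $u_v$ be the signed sum of the $u_e$ at $v$. Let $Z\subset\Aff$ be the space of \emph{flows}, on which all $u_v$ vanish. Let $\Omega$ be the complex of polynomial differential forms on $Z$ over $\Au$, with differential $H\iota$, where $\iota(du_e)=u_e$. We give $du_e$ the bidegree of $\xi$, and we give $1\in\Omega$ the bidegree $(0,-(N-1)(g+1))$.

\begin{lemma}\label{lm:affine}
There is an $\Au[u_e]$-linear quasi-isomorphism $\cG(\Aff)\to\Omega$ which preserves bidegrees and sends $\prod_{v\neq v_0}f[x_v,x_0]$ to $1$.
\end{lemma}

\begin{proof}
Put $y_v=x_v-x_0$, and define $\xi_v$ in the same way as $u_v$. Up to shift,
\[
\cG(\Aff)=\Au[y_v,u_e]/(f(x_v))\otimes\textstyle\bigwedge[\xi_e],\qquad d=\alpha\wedge+\iota_\lambda ,
\]
where $\alpha=\sum_{v\neq v_0}y_v\xi_v$ and $\lambda(\xi_e)=u_ef[x_{e^+},x_{e^-}]$. Choose a spanning tree. The $\xi_v$ with $v\neq v_0$ and the $\xi_e$ with $e$ outside the tree form a basis. On this basis define
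\[
\lambda'(\xi_v)=f[x_v,x_0]\,u_v,\qquad \lambda'(\xi_e)=Hu_e .
\]
Before dividing by the $f(x_v)$, we have $\lambda(\alpha)=\sum_v f(x_v)u_v=\lambda'(\alpha)$, and $\lambda\equiv\lambda'$ modulo the $y_v$. Since the $y_v$ form a regular sequence, $\lambda-\lambda'$ is the contraction with $\alpha$ of a homogeneous bivector $\sum_{e<e'}\Theta_{ee'}\partial_{\xi_e}\partial_{\xi_{e'}}$. Conjugating by $\prod(1\pm\Theta_{ee'}\partial_{\xi_e}\partial_{\xi_{e'}})$ replaces $\lambda$ by $\lambda'$, and this automorphism is the identity in homological degree $0$.

The new complex is the tensor product of $\Omega$ with one complex for each $v\neq v_0$, namely
\[
\Au[x_v,u_v]/(f(x_v))\otimes\textstyle\bigwedge[\xi_v],\qquad d=y_v\xi_v+u_vf[x_v,x_0]\partial_{\xi_v}.
\]
Its homology is spanned by $f[x_v,x_0]$ in degree $0$. Taking the coefficient of $x_v^{N-1}$ in degree $0$ is a $u_v$-linear map to $\Au[u_v]/(u_v)$, and a homotopy equivalence over $\Au$. The $q$-degree of the product in the statement is $(1-N)(|E|+|V|)+2(N-1)(|V|-1)=-(N-1)(g+1)$.
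\end{proof}

Now fix a smooth projective scheme $Y$ over $\Z$ with a $\mathbb{G}_m$-action, and an equivariant map $\pi\colon Y\to(\PP^1)^E$ which identifies the preimage of the affine part with $Z$. We write $\cO(m)$ also for its pull-back to $Y$. Call a rational $1$-form $\omega$ on $Z_\F$ \emph{normalized} if its coefficients are homogeneous of degree $-1$ and $\iota\omega=1$.

\begin{definition}
Let $\cL$ be an invertible sheaf of rational functions on $Y_\F$ which equals $\cO$ on $Z$. A \emph{certificate} for $\cL$ consists of a cover by invariant open sets $U_0,\ldots,U_n$, the form $\omega_0=0$, and normalized forms $\omega_1,\ldots,\omega_n$. We require that $Z\subset U_0$, that $1\in\cL(U_0)$, and that the coefficients of $\omega_i-\omega_j$ lie in $\cL(U_i\cap U_j)$.
\end{definition}

A certificate for $\cL$ is also one for every larger sheaf.

\begin{proposition}\label{prp:criterion}
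There is a constant $c$, depending only on the band diagram, on $Y$ and on $N$, with the following property. If $\cO(m-c)$ has a certificate over $\F$, then for every potential of degree $N$ over $\F$, the complex $C(L_m)$ contains a cycle of bidegree $(0,(N-1)(1-g))$ with non-zero Lee coefficient.
\end{proposition}

\begin{proof}
Extend $\Omega$ to $Y$ as $\cF=\bigoplus_k\bigwedge^kZ^*\otimes\cO(-k)\otimes\Au$, with differential $H\iota$. As $\cG$ is coherent, the map of Lemma \ref{lm:affine} extends to a chain map
\[
\cG\to\pi_*\cF(c_1)\to R\pi_*\cF(c_1)
\]
for some $c_1\geq 0$. Let $\mathcal{C}$ be its cone, where $R\pi_*$ is represented by a \v{C}ech complex. The homology sheaf $\mathcal H$ of $\mathcal{C}$ is coherent and vanishes on $\Aff$. So the natural map $\mathcal H\to\mathcal H(c_0)$ is zero for some $c_0$.

The \v{C}ech complex of $\PP$ has length $|E|$, the terms of $\mathcal{C}$ are flat over $\Au$, and $A$ has a projective resolution over $\Au$ of length at most $N+1$. Filter by the \v{C}ech degree and the degree in this resolution. With $c_2=c_0(|E|+1)(N+2)$, it follows that the natural map
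\[
\mathbb{H}^*(\mathcal{C}(m-c_2)\otimes A)\to\mathbb{H}^*(\mathcal{C}(m)\otimes A)
\]
is zero, for all $m$ and all potentials. Therefore, for each class in $\mathbb{H}^0(Y,\cF(m-c_2)\otimes A)$, there is a class in $\mathbb{H}^0(\cG(m)\otimes A)$ with the same restriction to the affine part.

Put $c=c_2+1$. Given a certificate for $\cO(m-c)$, the $0$-cochain $H(1-\iota\omega_i)$ and the $1$-cochain $\pm(\omega_i-\omega_j)$ add up to a cocycle for $\cF(m-c_2)\otimes A$. It has bidegree $(0,(N-1)(1-g))$, and it restricts to $H$ on $Z\subset U_0$. By (\ref{eq:cech}) we get a cycle in $C(L_m)$ of the same bidegree. The cut maps send it to $H\prod_{v\neq v_0} f[x_v,x_0]$, whose Lee coefficient is $b_1^{|V|}\neq 0$.
\end{proof}

\section{The tetrahedron}\label{sec:tetra}

Consider the band diagram of the planar graph $K_4$. In this section $x,y,z$ denote the flows along the three outer edges. They are coordinates on $Z$, and the flows along the inner edges are $y-z$, $z-x$ and $x-y$.

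A \emph{flat} is a non-zero subspace of $Z$ cut out by some of these six forms. The flats are $Z$, six planes, and the seven lines spanned by
\begin{gather*}
\beta_0=(1,1,1),\quad \beta_1=(1,0,0),\quad \beta_2=(0,1,0),\quad \beta_3=(0,0,1),\\
\rho_1=(0,1,1),\quad \rho_2=(1,0,1),\quad \rho_3=(1,1,0).
\end{gather*}
Compactify $Z$ to $\PP^3$. At infinity, blow up the seven points and then the six lines given by the flats. The resulting scheme $Y$ has one boundary divisor $D_S$ for each flat $S$, and each $u_e$ extends to a morphism $Y\to\PP^1$. We use three properties, which are immediate from the construction.
\begin{itemize}
\item The pole order of a rational function along $D_S$ is its degree $\deg_S$ in the variables along $S$. Hence $\cO(m)=\cO(\sum\mu(S)D_S)$, where $\mu(S)$ is the sum of the $m_e$ with $u_e|_S\neq0$.
\item The divisors $D_S$ and $D_{S'}$ are disjoint unless one flat contains the other.
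\item Let $V(\lambda)\subset Y$ be the closure of the kernel of a linear form $\lambda$. It is disjoint from $D_S$ if $\lambda|_S\neq 0$ and $S\cap\ker\lambda$ is a flat or zero.
\end{itemize}

We choose the twisting in terms of three integers $a,\nu,\kappa$:
\begin{equation}\label{eq:weights}
\begin{gathered}
m_x=a+\kappa,\qquad m_y=m_z=10a+\nu,\\ m_{y-z}=-a-\nu,\qquad m_{z-x}=m_{x-y}=-10a .
\end{gathered}
\end{equation}
The numbers $\mu(S)$ are listed in Table \ref{tb:mu}.

\begin{table}[ht]
\begin{tabular}{|c|c||c|c|}
\hline
$S$ & $\mu(S)$ & $S$ & $\mu(S)$\\
\hline\hline
$Z$ & $\kappa+\nu$ & $\beta_0$ & $\kappa+2\nu+21a$\\
$x=0$ & $\nu-a$ & $\beta_1$ & $\kappa-19a$\\
$y=0$,\ $z=0$ & $\kappa-10a$ & $\beta_2$, $\beta_3$ & $-a$\\
$y=z$ & $\kappa+2\nu+a$ & $\rho_1$ & $2\nu$\\
$z=x$,\ $x=y$ & $\kappa+\nu+10a$ & $\rho_2$, $\rho_3$ & $\kappa$\\
\hline
\end{tabular}
\vspace{0.2cm}
\caption{\label{tb:mu}The pole orders for the twisting (\ref{eq:weights}).}
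\end{table}

Put $\ell=y+z-x$ and $\eta=y-z$.

\begin{lemma}\label{lm:cert}
Let $1\leq c\leq\nu\leq a-c$ and $|\kappa|\leq 5a$. The sheaf $\cO(\sum(\mu(S)-c)D_S)$ has a certificate over $\F$ in each of the following cases.
\begin{enumerate}
\item[(a)] For $n=a+c$ there is $j$ with $\binom nj\neq0$ in $\F$, $\kappa\geq 2j+c$ and $2\nu\geq 2(n-j)+c$.
\item[(b)] $\chr\F=2$ and $\kappa\geq c$.
\end{enumerate}
The sheaf $\cO(\sum(-\mu(S)-c)D_S)$ has a certificate over $\F$ in each of the following cases.
\begin{enumerate}
\item[(c)] $\kappa=-c$.
\item[(d)] $\kappa\geq0$, and for $n=a-c$ we have $(yz)^n\in(x,\,\ell^{\,n+\kappa+c},\,\eta^{2\nu+c})$ in $\F[x,y,z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the sheaf as $\cO(\sum d_SD_S)$, and call $D_S$ \emph{negative} if $d_S<0$. Let $U_0$ be the complement of the negative divisors. We have to cover the negative divisors by invariant open sets $U_i$, and find normalized forms $\omega_i$ regular on $U_i\cap Z$, such that
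\begin{enumerate}
\item[(i)] $\deg_S\omega_i\leq d_S$ whenever $d_S\geq 0$;
\item[(ii)] $\deg_S(\omega_i-\omega_j)\leq d_S$ whenever $D_S$ is negative and meets $U_i\cap U_j$.
\end{enumerate}
Here the degree of a form is the largest degree of its coefficients.

In cases (a) and (b), the negative divisors belong to the three coordinate planes and to $\beta_1,\beta_2,\beta_3$. In case (b), $V(\ell)$ misses all six, because $\ell$ vanishes on $\rho_1,\rho_2,\rho_3$. So $d\ell/\ell$ on the complement of $V(\ell)$ is a certificate. In case (c) we have $d_S\geq0$ for all $S\subset\{y=0\}$, so $dy/y$ on the complement of $V(y)$ is a certificate.

\emph{Case} (a). Put $t=\ell/\eta$, and write
\[
G=\frac{(-1)^j(1-t^2)^n}{\binom nj\,t^{2j}}=G_-+1+G_+ .
\]
Here $G_-$ and $G_+$ are polynomials in $t^{-1}$ and $t$ without constant term, of degrees at most $2j$ and $2(n-j)$. Define
\[
\omega_1=\frac{d\ell}{\ell}+G_-\frac{dt}{t},\qquad \omega_2=\frac{d\eta}{\eta}-G_+\frac{dt}{t},\qquad\mbox{so that}\quad \omega_1-\omega_2=G\,\frac{dt}{t}.
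\]
Both forms are normalized. The coefficients of $\omega_1$ are combinations of $\eta^i/\ell^{i+1}$ with $0\leq i\leq 2j$. Those of $\omega_2$ are combinations of $\ell^i/\eta^{i+1}$ with $0\leq i\leq 2(n-j)$.

Let $U_1$ be the complement of $V(\ell)\cup D_{x=0}$. Let $U_2$ be the complement of $V(\eta)\cup D_{y=0}\cup D_{z=0}\cup D_{\beta_1}$. The only negative divisor that $V(\ell)$ can meet is $D_{x=0}$, and this divisor lies in $U_2$. So $U_1$ and $U_2$ cover the negative divisors.

The form $\omega_1$ has positive degree only along $\rho_2$ and $\rho_3$, where the degree is at most $2j\leq\kappa-c$. The form $\omega_2$ has positive degree only along flats in $\{y=z\}$, where the degree is at most $2(n-j)\leq 2\nu-c$. By Table \ref{tb:mu} this gives (i).

The only negative divisors meeting $U_1\cap U_2$ are $D_{\beta_2}$ and $D_{\beta_3}$. Along both lines, $\ell$ and $\eta$ have degree $1$, while $\eta^2-\ell^2=(x-2z)(2y-x)$ has degree at most $1$. So $G$ has degree at most $-n=-a-c$ there, which gives (ii).

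\emph{Case} (d). The negative divisors belong to $\rho_1,\rho_2,\rho_3$ and to the flats not contained in a coordinate plane. Write
\[
(yz)^n=xG_0+\ell^{\,n+\kappa+c}G_1+\eta^{2\nu+c}G_2
\]
with homogeneous $G_i$. Put $\psi=\ell^{\,n+\kappa+c}G_1/(yz)^n$ and $\chi=\eta^{2\nu+c}G_2/(yz)^n$, and define
\[
\omega_1=(1-\psi)\frac{dx}{x}+\psi\frac{d\ell}{\ell},\qquad
\omega_2=\omega_1-\chi\Big(\frac{dx}{x}-\frac{dy}{y}\Big),\qquad \omega_3=\frac{dx}{x}.
\]
These forms are normalized. On $Z$, their poles lie in $xyz=0$, in $yz=0$ and in $x=0$, respectively.

Let $U_1$ be the complement of $V(x)\cup V(y)\cup V(z)$. Let $U_2$ be the complement of $V(y)\cup V(z)$ and of all negative divisors except $D_{\rho_1}$. Let $U_3$ be the complement of $V(x)$ and of all negative divisors except $D_{\rho_2},D_{\rho_3}$. The only negative divisors met by $V(x),V(y),V(z)$ are $D_{\rho_1},D_{\rho_2},D_{\rho_3}$, respectively. So the three sets cover the negative divisors.

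The functions $\psi$ and $\chi$ have degree at most $0$ along $\{x=0\}$, at most $n=a-c$ along $\beta_2$ and $\beta_3$, and at most $2n$ along any flat. This gives (i). For (ii), note that $\deg_{\rho_1}\chi\leq-2\nu-c$. Along $\rho_2$ and $\rho_3$, the form $\ell$ has degree $0$, the polynomial $G_1$ has degree at most $n-\kappa-c$, and $(yz)^n$ has degree $n$. So $\psi$ has degree at most $-\kappa-c$ there.
\end{proof}

To use (a) in all characteristics but one at the same time, we need some arithmetic.

\begin{lemma}\label{lm:lucas}
Let $p$ be a prime and $c\geq1$. There are arbitrarily large $e$ such that, for $n=p^e+2c$ and every prime $p'\neq p$, some $j$ with $4c\leq j\leq p^e/3$ satisfies $p'\nmid\binom nj$.
\end{lemma}

\begin{proof}
For $0<|i|\leq 2c$, let $n_i$ be the part of $p^{e_0}+i$ prime to $p$, where $e_0$ is so large that all $n_i\geq5$. Let $e\equiv e_0$ modulo the order of $p$ in $(\Z/\prod n_i^2)^\times$. Then $p^e+i$ is the product of $n_i$ and a number coprime to $n_i$. So for large such $e$, every prime power dividing $p^e+i$ is at most $p^e/4$.

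Let $Q\geq 1$ be the largest power of $p'$ such that the remainder $r$ of $n$ modulo $Q$ is less than $4c$. Then $Q$ divides $n-r=p^e+i$ for some $|i|\leq 2c$, so $Q\leq p^e/4$. By maximality, the remainder of $n$ modulo $p'Q$ is $r+dQ\geq 4c$, with $d<p'$. Let $j=r+d'Q$ with $d'\leq d$ minimal such that $j\geq4c$. Then $j<4c+Q\leq p^e/3$, and $\binom nj\equiv\binom{d}{d'}\not\equiv0 \bmod p'$ by Lucas' theorem.
\end{proof}

Call a tangle \emph{vertical} if it has no closed components and its ends are oriented and connected as in $\vt$. For an odd prime $p$ let $\Pi_p=\{p\}$. Let $\Pi_2$ be the set of all characteristics other than $2$.

\begin{proposition}\label{prp:tangle}
Let a prime $p$ and positive integers $N_0,m_0$ be given. There are a vertical tangle $T_1$ and integers $w\geq 1$ and $l\geq w+m_0+1$ such that, for every potential of degree $N\leq N_0$ over a field $\F$, the complex $T=q^{-2(N-1)}T_1$ satisfies
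\[
[l+1]\preceq T\preceq[\infty]\quad\mbox{if }\chr\F\in\Pi_p,\qquad\quad [1]\preceq T\preceq[w]\quad\mbox{otherwise}.
\]
\end{proposition}

\begin{proof}
The link of $K_4$ has one component for each face. Two of these components miss the band of the edge $x$. Add two chords inside the central disc which join them to one of the other components. For the enlarged diagram, $g=5$ and we use the compactification $Y\times(\PP^1)^2$.

Let $c$ be six times a positive integer which serves as the constant of Proposition \ref{prp:criterion} for both diagrams and all $N\leq N_0$. Give the new chords the twisting $c$. Removing the twist region of the edge $x$ leaves a vertical tangle $T_0$, which depends on $a$ and $\nu$ but not on $\kappa$. Let $\overline T_0$ be its mirror image. Note that $\Hom([-k],T_0)$ is $q^{2(N-1)}$ times the complex of the closure of the product $T_0[k]$, and likewise for $\overline T_0$.

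In cases (a) and (b) of Lemma \ref{lm:cert}, the certificate pulls back to $Y\times(\PP^1)^2$. Proposition \ref{prp:criterion} gives a cycle of $q$-degree $-4(N-1)$ for the closure of $T_0[a+\kappa]$. Hence $[-a-\kappa]\preceq q^{2(N-1)}T_0$, or equivalently $q^{-2(N-1)}\overline T_0\preceq[a+\kappa]$.

In cases (c) and (d), Proposition \ref{prp:criterion} gives a cycle of $q$-degree $-2(N-1)$ for the mirror image of the link of $K_4$. Attaching the two extra bands by the first map in (\ref{eq:cut}) gives a cycle of $q$-degree $0$ for the closure of $\overline T_0[-a-\kappa]$. Hence $[a+\kappa]\preceq q^{-2(N-1)}\overline T_0$.

Put $T_1=\overline T_0[c+1-a]$. We have shown
\[
T\preceq[\kappa+c+1]\ \mbox{ in cases (a), (b)},\qquad [\kappa+c+1]\preceq T\ \mbox{ in cases (c), (d)}.
\]
Case (c) gives $[1]\preceq T$ over every field. Case (a) with $j=n$ and $\kappa=2n+c$, together with (\ref{eq:cut}), gives $T\preceq[\infty]$ over every field. It remains to choose $a$ and $\nu$.

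If $p$ is odd, take $e$ from Lemma \ref{lm:lucas} and put $a=p^e+c$ and $\nu=p^e-c$. In every characteristic other than $p$, including $0$, case (a) holds with $\kappa=\kappa_0=2\lfloor p^e/3\rfloor+c$. In characteristic $p$, with $n=p^e$, we have
\[
(4yz)^n\equiv(\ell^2-\eta^2)^n=\ell^{2n}-\eta^{2n}\pmod x .
\]
So case (d) holds with $\kappa=\kappa_1=p^e-c$.

If $p=2$, take $a$ large and $\nu=c$. In characteristic $2$, case (b) holds with $\kappa_0=c$. In every other characteristic, $x,\ell,\eta$ are coordinates on $Z$, so all forms of degree $2n$ lie in $(x,\ell^{2n-3c},\eta^{3c})$. Thus case (d) holds with $\kappa_1=a-5c$.

In both cases put $w=\kappa_0+c+1$ and $l=\kappa_1+c$. The difference $l-w$ tends to infinity with $a$.
\end{proof}

\section{Isolating a characteristic}

Proposition \ref{prp:tangle} only places $T$ within a range of twists. We now turn this into an exact statement.

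Fix $l\geq 1$. For a vertical tangle $T$, place $T$ on the left and $[l]$ on the right, as two bands joining the upper arc of $\hz$ to the lower one. This creates a closed component between the bands. Add a third band $[l+1]$, along a chord above the upper arc whose feet lie on the two sides of the foot of $T$. The result is again a vertical tangle. We denote its complex, shifted by $q^{2(N-1)}$, by $\Cl(T)$. This operation preserves $\preceq$.

\begin{lemma}\label{lm:clamp}\mbox{ }
\begin{enumerate}
\item If $[1]\preceq T\preceq[w]$, then $[0]\preceq\Cl(T)\preceq[w]$.
\item If $[l+1]\preceq T\preceq[\infty]$, then $[l]\preceq\Cl(T)\preceq[l]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bounds come from cutting the third band together with the right band in (1), and together with the left band in (2).

By (\ref{eq:twist}), the complex $\Cl([1])$ starts with $q^{1-N}\hz$ in degree $0$, and its first differential consists of differences of dots. These annihilate the saddle $\vt\to\hz$. So the saddle is a chain map, and $[0]\preceq\Cl([1])$.

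For (2) it suffices to show that the cut map $\Cl([l+1])\to[l]$ has a section up to homotopy. Use (\ref{eq:twist}) for the left and the third band, and filter $\Hom([l],\Cl([l+1]))$ by the sum $i$ of their homological degrees. For $i\leq 2l+1$ both bands are cut. The corresponding terms are then copies of $\End([l])\simeq\End(\vt)$, with homology in degree $0$ only. For $i\geq 2l+2$, the terms are supported in internal degrees $\geq-2l$.

In the spectral sequence, the differentials of $\mathrm{id}_{[l]}\in E_1^{0,0}$ lie in the groups $E^{i,1-i}$. These vanish for $i\geq2$. For $i=1$ we get the differences of the dots at the two feet of the left band, and at the two feet of the third band. All four feet lie on the left strand of $[l]$, so these differences are null-homotopic. Hence $\mathrm{id}_{[l]}$ survives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isolate}]
Throughout, $f$ ranges over the potentials of degree at most $N_0$. We show that for every knot $K$ there is a knot whose invariants are $s_f(K)$ in the characteristics of $\Pi_p$, and $0$ in all others. For odd $p$ this is the theorem. For $p=2$, subtract this knot from $K$ in $\mathfrak{C}$.

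The knots $K$ with this property form a subgroup of $\mathfrak{C}$. It therefore suffices to treat the difference of two knots related by a crossing change. Such a pair can be written as $K_0,K_1$, where $K_m$ is obtained by inserting $[m]$ into a fixed diagram. For $m<0$, the complex of $[m]$ in Lemma \ref{lm:twist} does not depend on $m$ in degrees greater than $2m$. So there is an $m_0$, depending only on the diagram, such that $H^0(\widetilde C(K_m))$, and hence $s_f(K_m)$, is constant for $m\leq-m_0$.

Take $T$, $w$ and $l$ from Proposition \ref{prp:tangle}. The $q$-shifts in $T$ and in $\Cl$ cancel, so $\Cl(T)$ is the complex of a vertical tangle. For $j=0,1$ let $J_j$ be the knot obtained by inserting $\Cl(T)[j-l]$ into the diagram. In the characteristics of $\Pi_p$, Lemma \ref{lm:clamp}(2) gives $s_f(J_j)=s_f(K_j)$. In the others, Lemma \ref{lm:clamp}(1) gives
\[
s_f(K_{w+j-l})\leq s_f(J_j)\leq s_f(K_{j-l}).
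\]
Both bounds equal $s_f(K_{-m_0})$. Thus $J_1\#-J_0$ is the required knot for $K_1\#-K_0$.
\end{proof}

\section{Dependence on the rank}\label{sec:braid}

Fix $M\geq2$. Let $F$ be the positive full twist on $M$ strands, and let $\delta$ be a positive $M$-braid whose closure is a knot.

\begin{theorem}\label{thm:braid}
Let $k$ be large, and let $n$ be large compared with $k$. Let $J_M$ be the closure of $\beta=\sigma_1^{-2n}F^k\delta$, and let $w$ be the writhe of $\beta$. Then for every potential $f$, of any degree $N$,
\[
s_f(J_M)=w-M+1+\frac{2}{N-1}\min\{N-i\mid 1\leq i\leq M-1,\ b_i\neq0\}.
\]
In particular, $s_f(J_M)=w-M+1$ for $N<M$.
\end{theorem}

In this section we shift the complex of each braid so that its oriented resolution $\one$ appears unshifted. The reduced complex of $J_M$ is then $q^{(N-1)(w-M+1)}\Hom(\one,\beta)/x_1$.

Call a map between braids \emph{canonical} if it has bidegree $(0,0)$ and non-zero Lee coefficient. Composites and products of canonical maps are canonical. For a positive braid $\alpha$, the inclusion $z_\alpha\colon\one\to\alpha$ is canonical, and $H^0(\Hom(\one,\alpha))$ is a quotient of $A^{\otimes M}$. So if $\alpha^{-1}\alpha'$ is positive, there is a canonical map $\alpha\to\alpha'$, unique up to homotopy and a scalar.

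Let $u_r\colon\one\to\sigma_1^{2r}$ be the map of homological degree $-2r$ given by $\zip$ into the lowest term of the complex in (F3). It spans the morphisms of its bidegree. The map $u_1$ is an isomorphism on summands where the two strands have different colors. Hence $u_1^{\otimes r}$ is a non-zero multiple of $u_r$. From now on $r=\binom M2$.

\begin{lemma}\label{lm:nilp}
For $k$ large, independently of $f$, the canonical map $\zeta\colon\sigma_1^{2r}\to F^k$ satisfies $\zeta\circ u_r\circ f[x_1,\ldots,x_{i+1}]\simeq0$ for $1\leq i\leq M-1$.
\end{lemma}

\begin{proof}
For maps $\phi,\phi'$ from $\one$ to braids, write $\phi\approx\phi'$ if they become homotopic after composing with canonical maps to a common braid. Any two canonical maps with the same source agree up to a scalar after composing with canonical maps to a high power of $F$. So $\approx$ is an equivalence relation, and it is compatible with products. For a positive braid $\alpha$ let $\phi^\alpha=\alpha^{-1}\otimes\phi\otimes\alpha$. The interchange law gives $\phi\otimes z_\alpha\simeq z_\alpha\otimes\phi^\alpha$, so $\phi\approx\phi^\alpha$.

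The full twist is a product of $r$ conjugates of $\sigma_1^2$. As $F$ is central, the conjugating braids can be chosen positive. The product of the corresponding conjugates of $u_1$ is a map $\omega\colon\one\to F$ of homological degree $-2r$, with $\omega\approx u_r$. The braids involved in this equivalence do not depend on $f$.

Since $F$ has $2r$ crossings, $-2r$ is the lowest degree of the complex $\Hom(\one,F)$. Its homology in this degree is a submodule of a free module, so it embeds in its localization. By (F4), the latter is spanned by the colorings with $M$ different colors. On these, $f[x_1,\ldots,x_{i+1}]$ vanishes. So this polynomial annihilates $\omega$.
\end{proof}

Put $\gamma=\sigma_1^{-2r}F^k\delta$, which is positive for $k\geq r$. Write $\beta=\sigma_1^{-2n'}\gamma$, and assume $n'>r$ and $w<0$. All dots act as zero on the reduced homology of a knot. Hence $H^0(\Hom(\one,\gamma)/x_1)$ is freely generated by $z_\gamma$ over $R$. The canonical map $\beta\to\gamma$ is an isomorphism on reduced homology after inverting $h$. Theorem \ref{thm:braid} therefore follows once we show that its image in degree $0$ is
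\begin{equation}\label{eq:ideal}
(b_1,\ldots,b_{M-1})\cdot z_\gamma .
\end{equation}

\begin{lemma}
The image contains (\ref{eq:ideal}).
\end{lemma}

\begin{proof}
The canonical map $\sigma_1^{2r}\to\sigma_1^{2r}\gamma=F^k\delta$ factors through $\zeta$. So Lemma \ref{lm:nilp} shows that $u_r\otimes\mathrm{id}_\gamma$ annihilates $b_iz_\gamma$ in reduced homology, for $1\leq i\leq M-1$.

By the dual of (F3), there is an exact triangle $\sigma_1^{-2n'}\to\one\xrightarrow{\partial}\mathcal W$. Here $\mathcal W=[W\to\cdots\to W]$ lies in degrees $0,\ldots,2n'-1$, its differentials are alternately $x_1-x_1'$ and $\zip\circ\unzip$, and $\partial=\zip$. Shift $\sigma_1^{2r}$ so that it lies in degrees $0,\ldots,2r$. The identity on the copies of $W$, together with $\zip$ on the last term, defines a chain map from it to $\mathcal W$. Its composite with $u_r$ is $\partial$. Hence $\partial\otimes\mathrm{id}_\gamma$ annihilates $b_iz_\gamma$, and this class lifts to $\beta$.
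\end{proof}

For $N<M$ we are done, because $b_N=1$. Assume $N\geq M$. Let $B$ be the web in which the $M$ strands merge to one edge and split again. We need four more standard facts \cite{RW,QR,ETW}.
\begin{itemize}
\item On a product $\Gamma$ of webs $W_i$, and on $B$, symmetric polynomials in the top dots $x_j$ and in the bottom dots $x_j'$ agree.
\item $\Hom(B,\one)=R[x_1,\ldots,x_M]/(f[x_1],f[x_1,x_2],\ldots,f[x_1,\ldots,x_M])$, the equivariant cohomology of a partial flag variety. We denote its generator by $\varpi$.
\item $B\sigma_i$ is equivalent to a $q$-shift of $B$ in homological degree $-1$.
\item $\Hom(B,\Gamma W_i)\cong\Hom(B,\Gamma)\otimes_{S^{s_i}}S$ up to shift, by digon removal. Here $S=R[x_1',\ldots,x_M']$, and $S^{s_i}$ is the subring symmetric in $x_i',x_{i+1}'$.
\end{itemize}

\begin{lemma}
The image is contained in (\ref{eq:ideal}).
\end{lemma}

\begin{proof}
Put $c_j=\sum_{i<j}x_i+\sum_{i>j}x_i'$. Then $\sum_j(x_j-x_j')c_j=e_2(x)-e_2(x')$, which acts as zero. For a web or braid $\Gamma$ we can therefore form the complex
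\begin{gather*}
\Psi(\Gamma)=\Hom(B,\Gamma)/x_1\otimes\textstyle\bigwedge[\xi_1,\ldots,\xi_M]\otimes\F[v],\\
d=d_\Gamma+\sum_j\big((x_j-x_j')\xi_j+v\,c_j\partial_{\xi_j}\big),
\end{gather*}
where $\xi_j$ and $v$ have homological degrees $1$ and $2$. Composition with $\varpi$ gives a natural chain map $\Hom(\one,\Gamma)/x_1\to\Psi(\Gamma)$.

We first show that $v^{-1}\Psi(\Gamma W_i)$ is acyclic for every product $\Gamma$ of webs $W_j$. Let $\mathcal R$ be the polynomial ring over $R$ on the top and bottom dots of $\Gamma$, modulo equality of symmetric polynomials. By digon removal, our complex is $\Hom(B,\Gamma)/x_1\otimes_{\mathcal R}\mathcal K$, where $\mathcal K$ is a complex of finitely generated free graded $\mathcal R$-modules. Modulo the maximal graded ideal of $\mathcal R$ we have $x_i'=\epsilon=-x_{i+1}'$ with $\epsilon^2=0$, and all other dots vanish. There the differential of $\mathcal K$ is $\epsilon D$, with $D=\xi_{i+1}-\xi_i-v\partial_{\xi_i}$. Since $D^2=v$ is invertible, this reduction is acyclic. By the graded Nakayama lemma, $\mathcal K$ is contractible.

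The cone of $z_\gamma\colon\one\to\gamma$ is made of webs $\Gamma W_i$. So $z_\gamma$ induces a quasi-isomorphism $v^{-1}\Psi(\one)\to v^{-1}\Psi(\gamma)$.

Next, $\Hom(B,\beta)\simeq\Hom(B\beta^{-1},\one)$ is equivalent, compatibly with $x_1$, to a module in homological degree $-w>0$. Filtering by the degree in the $\xi_j$ and $v$ gives $H^0(\Psi(\beta))=0$.

Now let $\theta z_\gamma$, with $\theta\in R$, be in the image from $\beta$. By naturality it vanishes in the homology of $\Psi(\gamma)$. Hence $\theta\varpi$ is a boundary in $v^{-1}\Psi(\one)$. The $\xi$-free part of any boundary lies in the ideal generated by the $x_j$. Setting all $x_j=0$ maps $\Hom(B,\one)$ onto $R/(b_1,\ldots,b_{M-1})$. Therefore $\theta\in(b_1,\ldots,b_{M-1})$.
\end{proof}

This completes the proof of Theorem \ref{thm:braid}.

\section{The joint image}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first sentence, and the necessity of (1) and (2), are contained in Proposition \ref{prp:basic}. Let $\Lambda_{N,p}$ be the group in condition (1).

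For $M\geq 3$, add trefoils or their mirror images to $J_M$ so as to subtract the even number $w-M+1$ from all invariants. Call the result $J_M'$, and let $J_2'=T(2,3)$. By Theorem \ref{thm:braid} we have $\sinv{p}{N}(J_M')=0$ for $N<M$. Now let $N=M\geq3$. If $p$ is a prime dividing $N$, then $b_1$ is the only non-zero $b_i$ with $i<N$, so $\sinv{p}{N}(J_N')=2$. Otherwise $b_{N-1}=Nh\neq0$, so $\sinv{p}{N}(J_N')=2/(N-1)$. In all cases $\sinv{p}{N}(J_N')$ generates $\Lambda_{N,p}$. Hence for each fixed $p$ the map
\begin{equation}\label{eq:onto}
(\sinv{p}{2},\ldots,\sinv{p}{N_0})\colon\mathfrak{C}\to\Lambda_{2,p}\times\cdots\times\Lambda_{N_0,p}
\end{equation}
is surjective.

Given $(a_{N,p})$, choose a knot with the prescribed values in characteristic $0$. By (2) and Proposition \ref{prp:basic}, it has the prescribed values at all but finitely many primes. At each remaining prime $p$, the error is realized by a knot, by (\ref{eq:onto}). By Theorem \ref{thm:isolate}, it is also realized by a knot whose invariants vanish in all other characteristics. Adding these finitely many knots gives $K$.
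\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:indep}]
Part (1) is immediate from Theorem \ref{thm:main}.

For (2), let $M\geq4$. Put $\delta_4=\sigma_2\sigma_1\sigma_3\sigma_2\sigma_1$, and use $\delta=\delta_4\sigma_4\cdots\sigma_{M-1}$ to define $J_M$. We claim that $2\tau(J_M)=w-M+1$.

Let $F_4$ be the full twist on four strands. The $4$-braid $\sigma_1^{-2n}F_4\delta_4$ has writhe $17-2n$, and its closure is the $(2,11-2n)$-cable of $T(2,3)$. By \cite{Hom}, the $(2,m)$-cable of $T(2,3)$ has $2\tau=m+3$ for all odd $m$. So here $2\tau=14-2n$, which is the writhe minus $3$. The braid $\beta$ arises from this one by positive stabilizations and by inserting positive crossings. The genus bound for $\tau$, applied to the resulting cobordism, gives $2\tau(J_M)\leq w-M+1$. The opposite inequality is the slice-Bennequin inequality \cite{Liv}.

Thus $\tau(J_M')=0$ for $M\geq4$. Suppose there is a non-trivial linear relation, and let $M$ be the largest $N$ for which $\sinv{0}{N}$ occurs in it. If $M\geq4$, evaluating on $J_M'$ gives a contradiction. So the relation only involves $\tau$, $\sinv{0}{2}$ and $\sinv{0}{3}$. These are linearly independent by \cite[Thm.1]{Lew}.
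\end{proof}

\end{document}
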